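\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\ud}{\mathrm{d}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}

\begin{document}

\begin{center}
{\Large\textbf{On the absence of crystalline order\\ in a weak random potential}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
Larkin predicted in 1970 that frozen disorder of any strength destroys the positional order of a
crystal in four or fewer dimensions. Theorems of this kind are known for lattice systems and for
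elastic surfaces. In this paper we prove the prediction for interacting particles in the continuum,
placed in a Gaussian random potential in dimension two, three or four. We give a criterion for the
absence of crystalline order and verify it for classical particles, bosons and fermions with
Lennard-Jones, soft or Coulomb interactions, at every density and every temperature including zero.
We also verify it for the vortex lattice of Ginzburg-Landau theory. If the power spectrum of the
potential has no zeros, then no density wave is macroscopically occupied, and in the thermodynamic
limit the diffraction measure is absolutely continuous away from the origin.
\end{abstract}

\noindent\textbf{AMS:} 82B21, 82B44, 82B10, 82D55

\section{Introduction}

A crystal is recognized by its Bragg peaks: at some wave vector $K\neq0$ the Fourier coefficient of
the density is proportional to the volume. Thermal fluctuations forbid this in two dimensions
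\cite{Me,FP,Ri}, but crystals are expected in three dimensions, and in two at zero temperature.
Larkin \cite{La} found that frozen impurities are far more destructive. In the form given by Imry and
Ma \cite{IM}, the argument is that shifting a region of size $\ell$ by half a period costs an elastic
energy $\ell^{d-2}$ and can gain $\ell^{d/2}$ from the impurities. For $d\leqslant4$ no crystal should
therefore survive, \emph{however weak} the disorder. Larkin had in mind the vortex lattice of a
superconductor. His conclusion is also the starting point of the theories of pinned Wigner crystals
and of the Bragg glass \cite{GL}.

The corresponding statement for magnets is a theorem. Aizenman and Wehr \cite{AW} proved that a random
field removes the magnetization of lattice spins with a continuous symmetry when $d\leqslant4$.
This was extended to quantum spins in \cite{AGL} and made quantitative by Dario, Harel and Peled
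\cite{DHP}. For the hard-core lattice gas on $\Z^2$, where the symmetry is discrete, see \cite{ACHP}.
Elastic surfaces in a random environment are known to delocalize for $d\leqslant4$ \cite{DHP2,DEHP}.
In all these models the degrees of freedom are attached to a given lattice. For particles there is
no such lattice. The period and orientation of a possible crystal are unknown and may vary in space,
dislocations are allowed, and the symmetry to be broken acts on space itself. As far as we know,
Larkin's prediction has not been proved for any such system.

A similar effect appears in the work of Jaeck, Pul\'e and Zagrebnov \cite{JPZ} on the perfect and mean-field
Bose gases. They showed that an arbitrarily weak random potential leaves no plane wave macroscopically
occupied. They first compare the occupations of different modes, by combining the convexity of the
free energy with a symmetry which exchanges the modes. They then use the fact that the occupations
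have a bounded sum, and conclude with a localization estimate for the eigenfunctions.

The first two steps have analogues for the density modes of a fully interacting system. Such a system
has no exact symmetry of this kind, but it has an approximate one. A shear of wave number $k$, applied
to the particles \emph{and to the noise which generates the potential}, preserves the law of the
disorder and costs a free energy density of order $|k|^2$. Convexity then shows that a macroscopically
occupied mode forces an occupation of order $|k|^{-4}$ on the modes at distance $k$ from it. For
$d\leqslant4$ these occupations do not have a bounded sum. No localization estimate is needed.

The argument does not use the periodicity of the mode, and so it gives more than Larkin's prediction.
We find that the density is asymptotically orthogonal to \emph{every} family of patterns whose entropy
per unit volume tends to zero. This excludes quasicrystals and singular continuous diffraction along
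with crystals. It also applies to all states of nearly minimal free energy.

Several ingredients are borrowed. The second variation under a long wave is Mermin's use of the
Bogoliubov inequality \cite{Me}. The passage from a susceptibility to a disorder fluctuation is the
inequality of Schwartz and Soffer \cite{SS}. Transforming the disorder together with the system is the
device of \cite{AW}, and is related to the statistical tilt symmetry of elastic models \cite{SVBO}.
We do not treat hard cores or non-Gaussian disorder, and we do not expect our exponents to be optimal.
The divergent but integrable peaks predicted for the Bragg glass are compatible with our results.

The paper is organized as follows. Section \ref{sec:models} describes the models. In Section
\ref{sec:criterion} we formulate a deformability condition and derive from it the absence of
crystalline order. In Section \ref{sec:proof} we verify the condition for particle systems
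(Subsection \ref{sec:particles}) and for vortex lattices (Subsection \ref{sec:vortex}).

\section{Notation and models}\label{sec:models}

Let $d\in\{2,3,4\}$, let $\Lambda:=\R^d/L\Z^d$ with $L$ a large integer, and let
$\Lambda^*:=(2\pi/L)\Z^d$. We divide $\Lambda$ into unit cubes $Q$. For a positive measure $n$ and a
function $U$ on $\Lambda$ we put
\[
\|n\|^2:=\sum_Q n(Q)^2,\qquad \|U\|_*^2:=\sum_Q\sup_Q|U|^2,
\]
so that $|\int U\ud n|\leqslant\|U\|_*\|n\|$. By the Sobolev inequality,
$\|U\|_*\leqslant C\|U\|_{H^d(\Lambda)}$. For a function $h$ on $\R^d$ we write $h_L$ for its
periodization and $\hat h(p):=\int e^{-ip\cdot x}h(x)\ud x$. Constants $c,C>0$ do not depend on $L$.

The random potential is
\begin{equation}
V(x):=\int_\Lambda w_L(x-y)\,\xi(\ud y),
\end{equation}
where $\xi$ is Gaussian white noise and $w$ is a real Schwartz function. Expectation over $\xi$ is
denoted by $\E$. The wave vectors to which the disorder couples form the open set
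\[
\cO:=\{p\in\R^d:\ p\neq0,\ \hat w(p)\neq0\}.
\]
For instance, $w(x)=\varepsilon e^{-|x|^2}$ gives $\cO=\R^d\setminus\{0\}$ for every $\varepsilon\neq0$.

By a \emph{model} we mean, for each $L$, a set of states $\varpi$ with the following data. Each state
has a finite free energy $\cE(\varpi)$ in the absence of an external potential. It also has a density
$n$, which is a random positive measure on $\Lambda$. We write $\langle-\rangle_\varpi$ for expectation
in the state, and $\rho_\varpi:=\langle n\rangle_\varpi$. The free energy in a continuous potential $U$ is
\begin{equation}
F(U):=\inf_\varpi\Big\{\cE(\varpi)+\int U\,\ud\rho_\varpi\Big\}.
\end{equation}
It is a concave function of $U$.

Our first class of models consists of $N=\lfloor\bar\rho|\Lambda|\rfloor$ \emph{particles}, with
$n=\sum_j\delta_{x_j}$. The density $\bar\rho>0$ and the inverse temperature $\beta\in(0,\infty]$ are
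arbitrary. The interaction energy $W$ is of one of two types.

\begin{enumerate}
\item[(A)] \emph{Short range.} Here $W=\sum_{i<j}\varphi_L(x_i-x_j)$, with $\varphi$ even and $C^2$ away
from the origin. For some $a\geqslant0$ and $b>d$ we require
\[
|\varphi(x)|+|x|^2|\nabla^2\varphi(x)|\leqslant C\bar\varphi(x),\qquad
\bar\varphi(x):=|x|^{-a}\mathbf 1_{|x|\leqslant1}+(1+|x|)^{-b},
\]
and $\varphi(x)\geqslant c|x|^{-a}$ near the origin. We also require that either $a>d$ or
$\varphi\geqslant0$. The Lennard-Jones, Yukawa and Gaussian potentials are examples.

\item[(B)] \emph{Jellium.} The pair potential is $|x|^{-\sigma}$, with $\sigma>0$ and
$d-2\leqslant\sigma<d$, and there is a neutralizing background. This includes $1/|x|$ in two and three
dimensions. We split $|x|^{-\sigma}=\Gamma(\sigma/2)^{-1}\int_0^\infty t^{\sigma/2-1}e^{-t|x|^2}\ud t$
into the part $\varphi$ from $t\geqslant1$ and the part $G$ from $t<1$. Up to a constant,
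\[
W=\sum_{i<j}\varphi_L(x_i-x_j)+W_{\rm lr},\qquad
W_{\rm lr}:=\frac1{2|\Lambda|}\sum_{p\in\Lambda^*\setminus\{0\}}\hat G(p)\,|\hat n(p)|^2,
\]
where $\hat n(p):=\int e^{-ip\cdot x}\ud n$. This $\varphi$ is non-negative and of type (A).
\end{enumerate}

A classical state is a symmetric probability measure on $\Lambda^N$, and
$\cE=\langle W\rangle-\beta^{-1}S$ with $S=-\int\varpi\ln(N!\,\varpi)$. A quantum state is a density
matrix on the symmetric or the antisymmetric subspace of $L^2(\Lambda^N)$. In that case
$\cE=\langle T+W\rangle-\beta^{-1}S$, with $T=-\frac12\sum_j\Delta_j$ and $S$ the von Neumann entropy.
The entropy term is omitted when $\beta=\infty$. The minimizers are the Gibbs states or the ground states.

Our second class is the \emph{Ginzburg-Landau} model in $d=2,3$. A state is a pair $(\psi,A)$ on $\R^d$
which is $L\Z^d$-periodic up to gauge transformations. The mean magnetic field is prescribed, compatibly
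with flux quantization, and is bounded uniformly in $L$. With $\kappa>0$ we set
\begin{equation}\label{GL}
\cE(\psi,A):=\int_\Lambda\Big(|\ud\psi-iA\psi|^2+|\ud A|^2+\frac{\kappa^2}2(1-|\psi|^2)^2\Big),
\qquad n:=|\psi|^2\ud x .
\end{equation}
Here $V$ describes random variations of the critical temperature, as in \cite{La}.

A \emph{random state} is a state depending measurably on $\xi$. Its excess free energy density is
\begin{equation}
\delta:=\frac1{|\Lambda|}\,\E\Big[\cE(\varpi)+\int V\ud\rho_\varpi-F(V)\Big]\geqslant0 .
\end{equation}
Thus $\delta=0$ in equilibrium, while a constraint which costs a surface energy gives $\delta=O(1/L)$.

Finally, we fix a compact set $\cK=-\cK\subset\cO$. A \emph{pattern} is a real trigonometric polynomial
$f$ on $\Lambda$ with frequencies in $\cK$ and $|f|\leqslant1$. We denote the set of patterns by $\cT$.
Since $f$ and $(-\Delta)^{-1}f$ are convolutions of $f$ with fixed Schwartz functions, their derivatives
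of each order are bounded uniformly in $f$ and $L$. Constants may depend on the model, on $w$ and on $\cK$.

\section{Deformability and crystalline order}\label{sec:criterion}

Let $k\in\Lambda^*$ with $0<|k|\leqslant1$, and let $\nu$ be a unit vector orthogonal to $k$. For
$|s|\leqslant\frac12$, and $\gamma$ one of the two functions $\cos(k\cdot x)$ and $\sin(k\cdot x)$, we
define the \emph{shear}
\begin{equation}
\Theta_{\gamma,s}(x):=x+s\gamma(x)\nu .
\end{equation}
It leaves $k\cdot x$ unchanged. Hence it is a volume-preserving diffeomorphism of $\Lambda$, with inverse
$\Theta_{\gamma,-s}$.

\begin{definition}\label{def}
A model is called deformable if there is a constant $C_0$, independent of $L$, with the following
properties. We write $\cE^+:=\cE+C_0|\Lambda|$.
\begin{enumerate}
\item[(i)] The infimum $F(U)$ is attained for each continuous $U$, and $F(0)\leqslant C_0|\Lambda|$.
Every state satisfies $\langle\|n\|^2\rangle_\varpi\leqslant C_0\cE^+(\varpi)$.

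\item[(ii)] For every state $\varpi$ and every shear there is a state $\varpi_{\gamma,s}$ whose mean
density is the image of $\rho_\varpi$ under $\Theta_{\gamma,s}$, and
\[
\sum_\gamma\big[\cE(\varpi_{\gamma,s})+\cE(\varpi_{\gamma,-s})-2\cE(\varpi)\big]
\leqslant\big(C_0s^2|k|^2+o(s^2)\big)\,\cE^+(\varpi).
\]
The term $o(s^2)$ may depend on $L,k,\nu$, but not on $\varpi$.

\item[(iii)] Let $\cA$ be a finite set of smooth functions with $|\nabla f|\leqslant D$, and let
$\lambda>0$. For every state $\varpi$ there are states $\varpi_f$ and probabilities $p_f$, $f\in\cA$,
such that $\sum_fp_f\rho_{\varpi_f}=\rho_\varpi$ and
\begin{align*}
\sum_fp_f\,\cE(\varpi_f)&\leqslant\cE(\varpi)+C_0\big(\lambda^2D^2|\Lambda|+\ln|\cA|\big),\\
\sum_fp_f\int f\,\ud\rho_{\varpi_f}&\geqslant
\Big\langle\max_{f\in\cA}\int f\,\ud n\Big\rangle_\varpi-\lambda^{-1}\ln|\cA| .
\end{align*}
\end{enumerate}
\end{definition}

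Property (i) is a form of superstability, and (ii) says that the shear modulus is finite. Property (iii)
says that one can find out cheaply which function in $\cA$ best fits the configuration. Throughout this
section the model is assumed to be deformable.

By (i) we have $|\int U\ud\rho_\varpi|\leqslant\frac12\cE^+(\varpi)+\frac12C_0\|U\|_*^2$. Consequently
$|F(U)|\leqslant C(|\Lambda|+\|U\|_*^2)$, and
\begin{equation}\label{apriori}
\cE^+(\varpi)+\langle\|n\|^2\rangle_\varpi\leqslant
C\Big(|\Lambda|+\|U\|_*^2+\cE(\varpi)+\int U\ud\rho_\varpi-F(U)\Big).
\end{equation}
Put $Z:=|\Lambda|+\|V\|_*^2$. The quantity $\|V\|_{H^d}^2$ is a weighted sum of squares of independent
standard Gaussian variables. The weights are bounded, and their sum is at most $C|\Lambda|$. Hence
\begin{equation}\label{Z}
\E Z\leqslant C|\Lambda|,\qquad \E\,e^{tZ}\leqslant e^{Ct|\Lambda|}\quad\text{for small }t>0 .
\end{equation}

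We first show that the disorder can follow a shear at a cost of order $|k|^2$.

\begin{lemma}\label{lem:noise}
The field $V_{\gamma,s}(x):=\int w_L(x-\Theta_{\gamma,s}y)\,\xi(\ud y)$ has the same law as $V$. Moreover
\[
Y_{\gamma,s}:=V_{\gamma,s}\circ\Theta_{\gamma,s}+V_{\gamma,-s}\circ\Theta_{\gamma,-s}-2V
\quad\text{satisfies}\quad\E\|Y_{\gamma,s}\|_*^2\leqslant Cs^4|k|^4|\Lambda| .
\]
\end{lemma}

\noindent\textbf{Proof:}
The shear preserves volume, so the two centered Gaussian fields have the same covariance. For
$x,y\in\R^d$ put $z=x-y$ and $q=\gamma(x)-\gamma(y)$. Then $Y_{\gamma,s}(x)$ is the integral against
$\xi$ of the periodization in $y$ of
\[
w(z+sq\nu)+w(z-sq\nu)-2w(z)=s^2q^2\int_{-1}^1(1-|r|)\,(\nu\cdot\nabla)^2w(z+rsq\nu)\,\ud r .
\]
We have $|q|\leqslant|k||z|$, and therefore $|z+rsq\nu|\geqslant|z|/2$. All $x$-derivatives of $q$ are
bounded by $|k|$. It follows that this kernel and its $x$-derivatives up to order $d$ are bounded by
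$Cs^2|k|^2(1+|z|)^{-d-1}$. The corresponding derivatives of $Y_{\gamma,s}(x)$ thus have variance at most
$Cs^4|k|^4$, and the Sobolev inequality gives the result. \hfill$\square$

\medskip
The next lemma contains the comparison of modes and the sum rule. Let
\[
\eta(\lambda):=\lambda^{(4-d)/8}\quad(d=2,3),\qquad \eta(\lambda):=|\ln\lambda|^{-1/4}\quad(d=4).
\]

\begin{lemma}\label{lem:key}
There is $\lambda_0>0$ such that, for $L$ large, $1/L\leqslant\lambda\leqslant\lambda_0$ and $f\in\cT$,
\[
\E\big[F(V)-F(V-\lambda f)\big]\leqslant C\lambda\,\eta(\lambda)\,|\Lambda| .
\]
\end{lemma}

\noindent\textbf{Proof:}
Put $g=-\lambda f$ and $\Phi(U):=\E F(V+U)$. For each $\xi$ let $\varpi$ be a minimizer for $V+g$, and
write $\rho=\rho_\varpi$. By (\ref{apriori}), each of $\cE^+(\varpi)$, $\|\rho\|^2$ and $\rho(\Lambda)$
is at most $CZ$.

Choose $k_0\in(0,1]$ such that the closed $k_0$-neighborhood $\cK'$ of $\cK$ lies in $\cO$. Let $u\neq0$
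be a real trigonometric polynomial with frequencies in $\cK'$. Then $u=w_L*h$ with $h$ real and
$\|h\|_2\leqslant C\|u\|_2$, so adding $tu$ to $V$ amounts to adding $th$ to $\xi$. The function
$t\mapsto F(V+g+tu)$ is concave. Since $\xi(h)$ has a density, this function is almost surely
differentiable at $0$, with derivative $\int u\,\ud\rho$. In particular $\int u\,\ud\rho$ is a random
variable which does not depend on the choice of minimizer. Gaussian integration by parts in $\xi(h)$
shows that $\Phi(g+tu)$ is smooth in $t$, and that
\begin{equation}\label{SS}
\Big|\partial_t^2\Phi(g+tu)\big|_{t=0}\Big|^2=\Big|\E\Big[\xi(h)\int u\,\ud\rho\Big]\Big|^2
\leqslant C\|u\|_2^2\;\E\Big(\int u\,\ud\rho\Big)^2 .
\end{equation}

Using $\varpi$ as a trial state for $V$ gives $F(V)-F(V+g)\leqslant\lambda\int f\ud\rho$. It is therefore
enough to prove that
\[
m:=|\Lambda|^{-1}\,\E\int f\,\ud\rho\quad\text{satisfies}\quad|m|\leqslant C\eta(\lambda).
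\]
Let $f_1=(-\Delta)^{-1}f$, and consider the symmetric matrix
$M:=-|\Lambda|^{-1}\E\int\nabla^2f_1\,\ud\rho$. Its trace is $m$. Let $\nu_*$ be a unit eigenvector for an
eigenvalue of largest modulus, and let
\[
\mathcal C:=\{k\in\Lambda^*:\ 0<|k|\leqslant k_0,\ |k\cdot\nu_*|\leqslant|k|/8\}.
\]
For $k\in\mathcal C$ let $\nu$ be the normalized projection of $\nu_*$ on $k^\perp$. Then
$|\nu-\nu_*|\leqslant\frac14$, so that
\begin{equation}\label{nu}
|\nu\cdot M\nu|\geqslant\tfrac12\|M\|\geqslant|m|/(2d).
\end{equation}
We put $u_\gamma:=\gamma\,\nu\cdot\nabla f_1$, which is bounded by $C$ and has frequencies in $\cK'$, and
\[
\chi_k:=-\sum_\gamma\partial_t^2\Phi(g+tu_\gamma)\big|_{t=0}.
\]

We first bound $\chi_k$ from below. Fix $\tau\in\R$ and let $t=\tau s$. We use $\varpi_{\gamma,\pm s}$ as a
trial state for the potential $V_{\gamma,\pm s}+g\pm tu_\gamma$. Taylor's formula gives
\[
|g\circ\Theta_{\gamma,s}+g\circ\Theta_{\gamma,-s}-2g|\leqslant C\lambda s^2 .
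\]
Since $\gamma$ is invariant under the shear and $\sum_\gamma\gamma^2=1$, it also gives
\[
\sum_\gamma\big(u_\gamma\circ\Theta_{\gamma,s}-u_\gamma\circ\Theta_{\gamma,-s}\big)
=2s\,(\nu\cdot\nabla)^2f_1+O(s^3).
\]
Together with (ii), these yield
\begin{multline*}
\sum_\gamma\big[F(V_{\gamma,s}+g+tu_\gamma)+F(V_{\gamma,-s}+g-tu_\gamma)-2F(V+g)\big]\\
\leqslant\big(Cs^2(|k|^2+\lambda)+o(s^2)\big)Z+CZ^{1/2}\sum_\gamma\|Y_{\gamma,s}\|_*
+2\tau s^2\int(\nu\cdot\nabla)^2f_1\,\ud\rho .
\end{multline*}
We take expectations, use Lemma \ref{lem:noise} and (\ref{Z}), divide by $s^2$ and let $s\to0$. The result is
\[
-\tau^2\chi_k\leqslant C(|k|^2+\lambda)|\Lambda|-2\tau|\Lambda|\,\nu\cdot M\nu .
\]
This holds for every real $\tau$. By (\ref{nu}) we conclude that
\begin{equation}\label{lower}
\chi_k\geqslant\frac{c\,m^2|\Lambda|}{|k|^2+\lambda}\qquad(k\in\mathcal C).
\end{equation}

Next we bound the sum of the $\chi_k^2$ from above. By (\ref{SS}),
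\[
\chi_k^2\leqslant C|\Lambda|\;\E\Big|\int e^{ik\cdot x}\nabla f_1\,\ud\rho\Big|^2 .
\]
Let $J$ be a fixed Schwartz function with $\hat J=1$ on $\cK'$. In the last integral $\rho$ may be replaced
by $J_L*\rho$, and $\|J_L*\rho\|_2\leqslant C\|\rho\|$. As $\nabla f_1$ is bounded, Parseval's identity and
(\ref{Z}) give
\begin{equation}\label{sumrule}
\sum_{k\in\mathcal C}\chi_k^2\leqslant C|\Lambda|^2\,\E Z\leqslant C|\Lambda|^3 .
\end{equation}

Comparing (\ref{lower}) with (\ref{sumrule}), we obtain
\[
m^4\,\frac1{|\Lambda|}\sum_{k\in\mathcal C}\frac1{(|k|^2+\lambda)^2}\leqslant C .
\]
The set $\mathcal C$ fills a fixed solid angle, and $\sqrt\lambda\geqslant L^{-1/2}$ is much larger than the
spacing of $\Lambda^*$. The normalized sum is therefore at least
$c\int_{\sqrt\lambda}^{k_0}r^{d-5}\ud r\geqslant c\,\eta(\lambda)^{-4}$ when $\lambda_0$ is small. This
proves the lemma. \hfill$\square$

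\medskip
A crystal may choose its period and position according to the disorder. We therefore need the same
estimate for many patterns at once.

\begin{lemma}\label{lem:max}
Let $\lambda$ and $L$ be as in Lemma \ref{lem:key}. Let $\cA\subset\cT$ be a non-random finite set with
$\ln|\cA|\leqslant\theta|\Lambda|$, where $\theta>0$ is small. Then
\[
\E\max_{f\in\cA}\big[F(V)-F(V-\lambda f)\big]\leqslant C\big(\lambda\,\eta(\lambda)+\sqrt\theta\,\big)|\Lambda| .
\]
\end{lemma}

\noindent\textbf{Proof:}
Let $F_f:=F(V-\lambda f)$, regarded as a function of $\xi$. Since $\|w_L*h\|_*\leqslant C\|h\|_2$, the bound
(\ref{apriori}) gives $|\nabla F_f|^2\leqslant CZ$. The Maurey-Pisier inequality \cite{Pi} states that a
locally Lipschitz function $X$ of independent standard Gaussian variables satisfies
$\E e^{t(X-\E X)}\leqslant\E e^{\pi^2t^2|\nabla X|^2/8}$. With (\ref{Z}) we get
$\E e^{t(\E F_f-F_f)}\leqslant e^{Ct^2|\Lambda|}$ for small $t>0$. Hence, by Jensen's inequality,
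\[
\E\max_{f\in\cA}(\E F_f-F_f)\leqslant t^{-1}\ln|\cA|+Ct|\Lambda| .
\]
We take $t=\sqrt\theta$ and apply Lemma \ref{lem:key}. \hfill$\square$

\medskip
Now let $\varpi$ be a random state with excess $\delta\leqslant1$, and decompose it as in (iii). For each
$f\in\cA$, the definition of $F(V-\lambda f)$ gives
\[
\lambda\int f\,\ud\rho_{\varpi_f}\leqslant\cE(\varpi_f)+\int V\ud\rho_{\varpi_f}-F(V)
+\max_{f'\in\cA}\big[F(V)-F(V-\lambda f')\big].
\]
We multiply by $p_f$, sum over $f$ and take expectations. Put $t:=\delta+\sqrt\theta+1/L$, and suppose that
$t$ is small. By (iii) and Lemma \ref{lem:max},
\[
\frac1{|\Lambda|}\,\E\Big\langle\max_{f\in\cA}\int f\,\ud n\Big\rangle_\varpi
\leqslant C\Big(\frac t\lambda+\lambda+\eta(\lambda)\Big).
\]
We choose $\lambda=t^{8/(12-d)}$ if $d<4$, and $\lambda=\sqrt t$ if $d=4$. In both cases
$\lambda\geqslant1/L$. If $t$ is not small, the left-hand side is still bounded by a constant, because of
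(\ref{apriori}). With the notation
\[
\zeta(t):=t^{1/5}\ \ (d=2),\qquad\zeta(t):=t^{1/9}\ \ (d=3),\qquad
\zeta(t):=[\ln(2+1/t)]^{-1/4}\ \ (d=4),
\]
we have proved our main result.

\begin{theorem}\label{thm}
Consider a deformable model, and in particular any model of Section \ref{sec:models}. Let $L$ be large, let
$\varpi$ be a random state with excess $\delta\leqslant1$, and let $\cA$ be a non-random finite set of
patterns with $\ln|\cA|\leqslant\theta|\Lambda|$. Then
\begin{equation}
\frac1{|\Lambda|}\,\E\Big\langle\max_{f\in\cA}\int f\,\ud n\Big\rangle_\varpi
\leqslant C\,\zeta\big(\delta+\sqrt\theta+1/L\big).
\end{equation}
\end{theorem}

The patterns $\pm\cos(K\cdot x)$ and $\pm\sin(K\cdot x)$, with $K\in\cK\cap\Lambda^*$, number at most
$C|\Lambda|$. This gives Larkin's statement.

\begin{corollary}
In equilibrium, and more generally whenever $\delta=O(1/L)$,
\[
\frac1{|\Lambda|}\,\E\Big\langle\max_{K\in\cK\cap\Lambda^*}|\hat n(K)|\Big\rangle_\varpi\leqslant
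\begin{cases}CL^{-1/5}(\ln L)^{1/10},&d=2,\\ CL^{-1/9},&d=3,\\ C(\ln L)^{-1/4},&d=4.\end{cases}
\]
\end{corollary}

For the Bose gas of \cite{JPZ}, the condensate leaves each single mode but survives in a narrow band. One
may ask whether a Bragg peak can survive in the same way, for instance in a polycrystal whose grains grow
with $L$. To answer this we pass to infinite volume.

Take random states with $\delta\to0$ as $L\to\infty$. Extend $n$ periodically to $\R^d$, and shift it by
an independent vector uniformly distributed in $\Lambda$. By (\ref{apriori}) the second moments of $n(Q)$
are uniformly bounded. The resulting laws are therefore tight for the vague topology, and every limit
point $P$ is translation invariant with finite second moments. By the ergodic theorem, $P$-almost every
$n$ has a \emph{diffraction measure} $\sigma_n$, defined by
\[
\lim_{R\to\infty}R^{-d}\int_{[0,R]^d}|h*n|^2\,\ud x=\int|\hat h|^2\,\ud\sigma_n
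\]
for Schwartz functions $h$. The Bragg peaks are the atoms of $\sigma_n$.

We shall use the following form of the Rokhlin-Sinai theorem \cite{Ka,DG}. Let $(\tau_z)_{z\in\Z^d}$ be a
measure-preserving action on a standard probability space. Let $\Pi$ be its Pinsker $\sigma$-algebra,
consisting of the sets $B$ for which the field $(\mathbf 1_B\circ\tau_z)$ has zero entropy. If $X\in L^2$
is orthogonal to $L^2(\Pi)$, then the spectral measure of $X$ is absolutely continuous in almost every
ergodic component. This is the ergodic case of the theorem applied to each component, on which $\Pi$
induces the Pinsker algebra of that component.

\begin{corollary}
For every limit point $P$ and $P$-almost every $n$, the measure $\sigma_n$ is absolutely continuous on
$\cO$. In particular it has no Bragg peak there.
\end{corollary}

\noindent\textbf{Proof:}
Let $h$ be real with $\hat h\in C_c^\infty(\cO)$, take $\cK=\mathrm{supp}\,\hat h$, and put
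$X(n):=\int h\,\ud n$. We may normalize $h$ so that $\sum_{z\in\Z^d}|h(x-z)|\leqslant1$ for all $x$. Let
$\tau_z$ be the translation for which $X(\tau_zn)=\int h(x-z)\,\ud n(x)$. We claim that
$\int_BX\,\ud P=0$ for every $B\in\Pi$.

Fix a small $\theta>0$. We approximate $B$ by a set $B'$ which depends on $n$ only in a bounded region and
has a $P$-null boundary. The entropy of a partition is continuous under such approximation. We can thus
arrange that $|\int_BX\ud P-\int_{B'}X\ud P|\leqslant\theta$, and that the field
$b_z:=\mathbf 1_{B'}\circ\tau_z$ has entropy at most $\theta^2$ per site.

Choose $\ell$ so large that $\theta\ell^d\geqslant\ln2$ and that the restriction of $b$ to a cube of side
$\ell$ has entropy at most $2\theta^2\ell^d$. Call a word on this cube \emph{frequent} if its probability
is at least $e^{-\theta\ell^d}$. There are at most $e^{\theta\ell^d}$ frequent words. By Markov's
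inequality, the other words have total probability at most $2\theta$.

Pack $\lfloor L/\ell\rfloor^d$ such cubes into $\Lambda$. Let $\cA$ consist of the patterns
$\sum_z\epsilon_zh_L(\cdot-z)$, where $\epsilon$ is a frequent word or zero on each cube, and vanishes
outside the cubes. Then $\ln|\cA|\leqslant2\theta|\Lambda|$. Theorem \ref{thm} applies to every translate
of $\cA$, and hence to the randomly shifted configuration.

We bound the maximum from below by letting each configuration use its own word $b$ on the cubes where that
word is frequent, and zero elsewhere. The second moments are uniformly bounded, so we may pass to the
limit $P$. This gives
\[
\int_{B'}X\,\ud P-\sqrt{2\theta}\,\|X\|_{L^2(P)}\leqslant C\zeta(\sqrt{2\theta}).
\]
Letting $\theta\to0$ we find $\int_BX\ud P\leqslant0$. Replacing $h$ by $-h$ proves the claim.

The claim holds equally for $h(\cdot-x)$, for every $x\in[0,1)^d$. By the theorem quoted above and Fubini's
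theorem, in almost every ergodic component the corresponding spectral measures are absolutely continuous
for almost every $x$. Their average over $x$ is the image of $|\hat h|^2\sigma_n$ in $\R^d/2\pi\Z^d$. Hence
$|\hat h|^2\sigma_n$ is absolutely continuous. Countably many functions $h$ suffice to cover $\cO$.
\hfill$\square$

\section{Proof of the deformability condition}\label{sec:proof}

\subsection{Particle systems}\label{sec:particles}

We begin with a standard superstability estimate. Let $\bar W:=\sum_{i<j}\bar\varphi_L(x_i-x_j)$, and put
$W_{\rm lr}=0$ in case (A).

\begin{lemma}\label{lem:stab}
For every configuration, $\|n\|^2+\bar W+W_{\rm lr}\leqslant C(W+CN)$.
\end{lemma}

\noindent\textbf{Proof:}
Choose $r_0\leqslant1$ such that $\varphi(x)\geqslant c|x|^{-a}$ for $|x|\leqslant r_0$. Let $S_1$ be the
sum of $|x_i-x_j|^{-a}$ over the pairs at distance at most $r_0$. Let $S_2$ be the pair sum of the
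periodization of $(1+|x|)^{-b}$. Divide $\Lambda$ into cubes of side $r$ and diameter at most $r_0$, with
occupation numbers $n_\alpha$. Since $b>d$,
\[
S_2\leqslant Cr^{-d}\sum_\alpha n_\alpha^2\leqslant Cr^{-d}(N+r^aS_1).
\]
We have $W-W_{\rm lr}\geqslant cS_1-CS_2$, and the negative term can be omitted if $\varphi\geqslant0$.
If $a>d$, we absorb it by taking $r$ small. In both cases $S_1+S_2\leqslant C(W-W_{\rm lr}+CN)$. It
remains to note that $W_{\rm lr}\geqslant0$, that $\bar W\leqslant S_1+CS_2$, and that
$\|n\|^2\leqslant N+CS_2$. \hfill$\square$

\medskip
In case (B), $\hat G(p)$ is a positive multiple of $\int_0^1t^{(\sigma-d)/2-1}e^{-|p|^2/4t}\ud t$. Therefore
\begin{equation}\label{Ghat}
|\nabla^j\hat G(p)|\leqslant C|p|^{\sigma-d-j}e^{-|p|^2/8}\ \ (j\leqslant2),\qquad
\hat G(p)\geqslant c|p|^{\sigma-d}\ \ (|p|\leqslant1).
\end{equation}
The long-range forces are not summable, but they do not resist a \emph{transverse} wave more than
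short-range forces do.

\begin{lemma}\label{lem:lr}
Let $W_{\rm lr}(\gamma,s)$ be the value of $W_{\rm lr}$ after all particles have been moved by
$\Theta_{\gamma,s}$. Then
\[
\sum_\gamma\partial_s^2W_{\rm lr}(\gamma,s)\big|_{s=0}\leqslant C|k|^2\big(W_{\rm lr}+\|n\|^2\big).
\]
\end{lemma}

\noindent\textbf{Proof:}
After the shear, $\hat n(p)$ becomes $\sum_je^{-ip\cdot x_j}e^{-is(p\cdot\nu)\gamma(x_j)}$. The second
derivative of its squared modulus at $s=0$, summed over $\gamma$, is
\[
(p\cdot\nu)^2\big(|\hat n(p+k)|^2+|\hat n(p-k)|^2-2|\hat n(p)|^2\big).
\]
Put $H(p):=(p\cdot\nu)^2\hat G(p)$ and $H(0):=0$. Shifting the summation variable, we see that the
left-hand side of the lemma equals
\[
\frac1{2|\Lambda|}\sum_{p\in\Lambda^*}|\hat n(p)|^2\big(H(p+k)+H(p-k)-2H(p)\big).
\]
The term $p=0$ vanishes because $k\cdot\nu=0$. For $p\neq0$ the second difference of $H$ is at most
$C|k|^2|p|^{\sigma-d}e^{-|p|^2/32}$. If $|p|\geqslant2|k|$, this follows from (\ref{Ghat}) and Taylor's
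formula. If $|p|<2|k|$, each of the three values of $H$ is at most
$C|k|^{2+\sigma-d}\leqslant C|k|^2|p|^{\sigma-d}$, since $d-2\leqslant\sigma<d$.

By (\ref{Ghat}), the terms with $|p|\leqslant1$ contribute at most $C|k|^2W_{\rm lr}$. By Parseval's
identity, the others contribute at most $C|k|^2\|n\|^2$. \hfill$\square$

\begin{proposition}
The classical, Bose and Fermi systems with interactions (A) or (B) are deformable, for every
$\bar\rho>0$ and every $\beta\in(0,\infty]$.
\end{proposition}

\noindent\textbf{Proof:}
We put $T=0$ in the classical case.

(i) The classical entropy is at most $\ln(|\Lambda|^N/N!)\leqslant|\Lambda|$. In the quantum case,
comparison with the perfect gas at chemical potential $-1$ gives
$\frac12\langle T\rangle-\beta^{-1}S\geqslant-C|\Lambda|$. By Lemma \ref{lem:stab}, for $C_0$ large,
\begin{equation}\label{control}
|\Lambda|+\langle T+\bar W+W_{\rm lr}+\|n\|^2\rangle_\varpi\leqslant C\,\cE^+(\varpi).
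\end{equation}
The infimum $F(U)$ is attained by a Gibbs state or a ground state. In the quantum case the Hamiltonian is
defined as a sum of quadratic forms, and it has compact resolvent.

To bound $F(0)$, divide $\Lambda$ into $N$ boxes of equal volume, with sides between $c$ and $C$. Place one
particle in a fixed smooth state, supported in a small ball at the center of each box, and symmetrize or
antisymmetrize. Then $\langle T+\bar W\rangle\leqslant CN$ and $S\geqslant-CN$. Each configuration of this
state satisfies
\[
\Big|\int u\,\ud n-\frac N{|\Lambda|}\int u\,\ud x\Big|\leqslant C|\Lambda|^{1/2}\|\nabla u\|_{H^d}\]
for all smooth $u$. By duality, $\sum_{p\neq0}|p|^{-2}(1+|p|^2)^{-d}|\hat n(p)|^2\leqslant C|\Lambda|^2$.
Since $\sigma\geqslant d-2$, (\ref{Ghat}) gives $W_{\rm lr}\leqslant C|\Lambda|$. Hence
$F(0)\leqslant C|\Lambda|$.

(ii) We obtain $\varpi_{\gamma,s}$ by moving every particle with $\Theta_{\gamma,s}$. This preserves
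Lebesgue measure, is unitary on $L^2(\Lambda^N)$ and commutes with permutations. The entropy and the
statistics are therefore unchanged.

The gradient $\nabla_j\Psi$ of a wave function becomes
$\nabla_j\Psi-s\nabla\gamma(x_j)\,(\nu\cdot\nabla_j\Psi)$. So the second difference in $s$ of the kinetic
energy is at most $2s^2|k|^2\langle T\rangle$.

A separation $z$ between two particles, or between periodic images, becomes $z+sq\nu$ with
$|q|\leqslant|k||z|$. By (A),
\[
|\varphi(z+sq\nu)+\varphi(z-sq\nu)-2\varphi(z)|\leqslant Cs^2|k|^2\bar\varphi(z).
\]
Finally, $W_{\rm lr}$ is a smooth function on the compact space $\Lambda^N$. Its second difference is thus
$s^2$ times the derivative in Lemma \ref{lem:lr}, up to an error $O(s^4)$ which is uniform in the
configuration. Property (ii) now follows from (\ref{control}).

(iii) Put $X_f:=\sum_jf(x_j)$ and
\[
\phi_f:=\Big(e^{\lambda X_f}\Big/\sum_{f'\in\cA}e^{\lambda X_{f'}}\Big)^{1/2},\qquad
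p_f:=\langle\phi_f^2\rangle_\varpi,\qquad \varpi_f:=\phi_f\,\varpi\,\phi_f/p_f .
\]
The functions $\phi_f$ are symmetric and $\sum_f\phi_f^2=1$. On average, the distribution of the positions
is therefore unchanged, and so are the mean density and the interaction energy. By the IMS localization
formula, the kinetic energy increases on average by
\[
\frac12\Big\langle\sum_f|\nabla\phi_f|^2\Big\rangle_\varpi
\leqslant\frac{\lambda^2}8\Big\langle\sum_f\phi_f^2|\nabla X_f|^2\Big\rangle_\varpi
\leqslant\frac18\lambda^2D^2N .
\]
The map $\varpi\mapsto\sum_fp_f\varpi_f$ is the identity classically, and is a unital channel in the
quantum case. Hence
\[
S(\varpi)\leqslant S\Big(\sum_fp_f\varpi_f\Big)\leqslant\sum_fp_fS(\varpi_f)+\ln|\cA| .
\]
This proves the first inequality of (iii). The second follows from
\[
\lambda\sum_f\phi_f^2X_f=\ln\sum_fe^{\lambda X_f}+\sum_f\phi_f^2\ln\phi_f^2
\geqslant\lambda\max_fX_f-\ln|\cA| .
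\]
\hfill$\square$

\subsection{Vortex lattices}\label{sec:vortex}

We end with the system for which Larkin made his prediction.

\begin{proposition}
The Ginzburg-Landau model (\ref{GL}) is deformable.
\end{proposition}

\noindent\textbf{Proof:}
Minimizers exist by the direct method in the Coulomb gauge. The state with $\psi=0$ and a constant magnetic
field has energy at most $C|\Lambda|$. Moreover
$\|n\|^2\leqslant\int|\psi|^4\leqslant C(\cE+|\Lambda|)$. This proves (i).

For (ii), we pull back $\psi$ and the one-form $A$ by $\Theta_{\gamma,-s}$, lifted to $\R^d$. This map
commutes with translations by $L\Z^d$ and is homotopic to the identity. It therefore preserves the gauge
periodicity and the magnetic fluxes. It also preserves volume, so the new density is the image of the old
one, and the last term of (\ref{GL}) is unchanged.

The forms $\ud\psi-iA\psi$ and $\ud A$ are transformed by the Jacobian matrix
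$1-s\,\nu\otimes\nabla\gamma$. Since $\nu\otimes\nabla\gamma$ has rank one, the action on one-forms and on
two-forms is affine in $s$, with a linear coefficient of norm at most $C|k|$. After a change of variables,
the energy is thus a quadratic polynomial in $s$ whose leading coefficient is at most $C|k|^2\cE$. This
proves (ii).

In a given state the density $n$ does not fluctuate. Property (iii) therefore holds with
$\varpi_f=\varpi$, and with all the weight on an $f$ which attains the maximum. \hfill$\square$

\end{document}
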